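# Jacquet's global converse conjecture for GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over any global field, twists of rank at most $\lfloor n/2\rfloor$ suffice in the converse theorem for $GL_n$. The twists may be required to be unramified at a given finite set of finite places. The best previous bound was $n-2$, and $\lfloor n/2\rfloor$ is optimal. We also show that, over every function field, twists of rank at most $(n-5)/4$ do not even force agreement with an automorphic representation at almost all places. For function fields and $n\ge 9$, this disproves the conjecture of Cogdell and Piatetski-Shapiro on character twists.

## 1. Introduction

Let $k$ be a global field with adele ring $\mathbb A$, and let $\Pi=\otimes'\Pi_v$ be an irreducible admissible representation of $GL_n(\mathbb A)$. We always assume that its central character is trivial on $k^\times$ and that its Euler product converges absolutely in a right half-plane.

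Let $\tau$ be a cuspidal automorphic representation of $GL_d(\mathbb A)$. The completed $L$-function $L(s,\Pi\times\tau)$ is *nice* if it and $L(s,\tilde\Pi\times\tilde\tau)$ are entire, are bounded in vertical strips, and satisfy
$$L(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)\,L(1-s,\tilde\Pi\times\tilde\tau).$$
For a finite set $S$ of finite places, let $\mathcal T^S(m)$ be the set of such $\tau$ with $1\le d\le m$ that are unramified at $S$. Put $\mathcal T(m)=\mathcal T^\emptyset(m)$.

### Previous results

Converse theorems deduce automorphy from niceness. They were proved for $n=2$ by Jacquet and Langlands [JLa], and for $n=3$ by Jacquet, Piatetski-Shapiro and Shalika [JPSS1]. Cogdell and Piatetski-Shapiro proved that $\mathcal T^S(n-1)$ suffices [CPS1], and then that $\mathcal T^S(n-2)$ suffices [CPS2]. These theorems underlie several of the known cases of functoriality [CPS3].

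Jacquet's conjecture [CPS2, §8, Conjecture 1] is that $n-2$ can be replaced by $\lfloor n/2\rfloor$. Its local consequence, on $\gamma$-factors over $p$-adic fields, was proved by Chai [Ch] and by Jacquet and Liu [JL1]. Jacquet and Liu [JL2] also gave a purely global proof of the $n-2$ theorem. The global conjecture was known for $n\le4$. To my knowledge, the bound $n-2$ had not been improved for any $n\geq5$.

### New results

**Theorem A.** *Let $n\ge3$ and let $S$ be a finite set of finite places. Suppose that $L(s,\Pi\times\tau)$ is nice for all $\tau\in\mathcal T^S(\lfloor n/2\rfloor)$.*

1. *If $S$ is empty, then $\Pi$ is cuspidal automorphic.*
2. *In general, there is an automorphic representation $\Pi'$ with $\Pi'_v\simeq\Pi_v$ for all $v\notin S$.*

Applying the theorem to a twist of $\Pi$ gives the variant with a fixed highly ramified character that is used for functoriality. Part 1 fails with $\lfloor n/2\rfloor-1$ for every $n\ge4$ (§6).

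Cogdell and Piatetski-Shapiro also conjectured that niceness for $\mathcal T(1)$ alone forces $\Pi$ to agree with an automorphic representation at almost all places [CPS2, §8]. This is false over function fields.

**Theorem B.** *Let $k$ be a global function field, $m\ge1$ and $n\ge4m+5$. There is an everywhere tempered $\Pi$, with trivial central character and unramified outside one place, such that:*

1. *$L(s,\Pi\times\tau)$ is nice for all $\tau\in\mathcal T(m)$;*
2. *no automorphic representation agrees with $\Pi$ at almost all places.*

So, over function fields and for $n\ge9$, the rank needed for this weaker conclusion lies between $n/4-1$ and $n/2$. We do not settle the conjecture on character twists over number fields.

### The idea

From a Whittaker function of $\Pi$ one builds two series $U$ and $V$, invariant under the rational points of two maximal parabolic subgroups. Earlier proofs aim directly at $U=V$. With few twists, one only learns that a single Fourier coefficient of $U-V$ vanishes.

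We study instead $E(g)=U(wg)-U(g)$, where $w$ is the transposition $(n-1,n)$. The same coefficient of $E$ vanishes. But $E$ is invariant under the rational points of $GL_{n-2}\ltimes M_{(n-2)\times2}$, so it can be expanded two columns at a time. This shows that a nonzero $E$ has a nonzero Whittaker-type coefficient along about half of the rows (Lemma 4.1), which is exactly the coefficient known to vanish.

## 2. Preliminaries

Put $G=GL_n$. Fix a nontrivial character $\psi$ of $k\backslash\mathbb A$ that is trivial on $\mathcal O_v$ for $v\in S$. Let $N_t\subset GL_t$ be the upper unitriangular group, with character $\psi(u)=\psi(\sum u_{i,i+1})$. We use the following standard subgroups of $G$:

- $P$ and $P'$, the parabolic subgroups of types $(n-1,1)$ and $(1,n-1)$;
- $N_{j,n-j}$, the unipotent radical of type $(j,n-j)$;
- $Y_t$, the unipotent radical of type $(t+1,1,\dots,1)$;
- $R_b$, the unipotent radical of type $(1,\dots,1,n-b)$, formed by the first $b$ rows of $N_n$.

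Write $[H]=H(k)\backslash H(\mathbb A)$. All unipotent groups $C$ below are generated by root subgroups, and $[C]$ has volume one. For a character $\chi$ of $[C]$ and a left $C(k)$-invariant function $f$, put
$$f^{C,\chi}(g)=\int_{[C]}f(cg)\overline{\chi(c)}\,dc .$$
For $1\le t\le n-1$ and $a=n-1-t$, put
$$J(h,x)=\begin{pmatrix}h&0&0\\x&I_a&0\\0&0&1\end{pmatrix},\qquad h\in GL_t,\quad x\in M_{a\times t}.$$

### Standard facts

We use the same four inputs as [CPS1, CPS2]; see also [Co].

**(F1) Whittaker models** [JS2, GK]. Each $\Pi_v$ is the unique irreducible quotient of its standard module $\Xi_v$, taken in Casselman–Wallach form if $v$ is archimedean. The module $\Xi_v$ has a unique $\psi_v$-Whittaker model and maps isomorphically onto it. If $v$ is finite and $t<n$, every function in $C_c^\infty(N_t(k_v)\backslash GL_t(k_v),\psi_v)$ has the form $h\mapsto W(\operatorname{diag}(I_{n-t},h))$ with $W$ in this model.

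Put $\Xi=\otimes'\Xi_v$, and let $W_\xi$ be the Whittaker function of $\xi\in\Xi$.

**(F2) Gauge estimate** [JPSS1, CPS1, J]. Given $\xi$ and a compact set $\Omega\subset G(\mathbb A)$, there are $c>0$ and a Schwartz–Bruhat function $\Phi\geq0$ on $\mathbb A^{n-1}$ such that
$$|W_\xi(\operatorname{diag}(ub\kappa,1)g)|\le|\det b|^{-c}\,\Phi(b_1,\dots,b_{n-1})\qquad(g\in\Omega).$$
Here $ub\kappa$ is an Iwasawa decomposition in $GL_{n-1}(\mathbb A)$.

**(F3) Local functional equation** [JPSS2, J]. Let $\tau_v$ be an irreducible generic representation of $GL_t(k_v)$. For $W$ in the Whittaker model of $\Xi_v$ and $W'$ in the $\psi_v^{-1}$-model of $\tau_v$, put
$$\Psi_v(s)=\int_{N_t\backslash GL_t}\int_{M_{a\times t}}W(J(h,x))W'(h)|\det h|^{s-\frac{a+1}2}\,dx\,dh,$$
$$\Psi_v^\vee(s)=\int_{N_t\backslash GL_t}W\begin{pmatrix}0&I_{a+1}\\h&0\end{pmatrix}W'(h)|\det h|^{s+\frac{a-1}2}\,dh .$$
These converge in a right and a left half-plane respectively. They continue meromorphically and satisfy
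$$\frac{\Psi_v^\vee(s)}{L(1-s,\tilde\Pi_v\times\tilde\tau_v)}=\omega_{\tau_v}(-1)^{n-1}\varepsilon(s,\Pi_v\times\tau_v,\psi_v)\frac{\Psi_v(s)}{L(s,\Pi_v\times\tau_v)}.$$
Both quotients are entire, have at most exponential growth in vertical strips, and equal $1$ for normalized unramified data.

**(F4) Completeness** [MW, II.1]. A rapidly decreasing continuous function on $[GL_t]$ is zero if it is orthogonal to all cusp forms and to all absolutely convergent Eisenstein series induced from cusp forms.

### Three lemmas

The first lemma is the familiar exchange of roots [GRS, §7.1]. An *exchange* is a pair of unipotent groups $C_X=D\rtimes X$ and $C_Y=D\rtimes Y$, with $X,Y$ vector groups, together with a character $\chi$ of $[D]$, such that:

- $X$ and $Y$ fix $\chi$;
- $[X,Y]\subset D$, and $\chi([x,y])=\psi(\langle x,y\rangle)$ for a perfect $k$-bilinear pairing.

We extend $\chi$ trivially to $X$ and to $Y$.

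**Lemma 2.1.** *If $f$ is smooth and left invariant under $C_X(k)$ and $C_Y(k)$, then*
$$f^{D,\chi}(g)=\sum_{x\in X(k)}f^{C_Y,\chi}(xg),\qquad f^{C_X,\chi}(g)=\int_{X(\mathbb A)}f^{C_Y,\chi}(xg)\,dx .$$
*The same holds with $X$ and $Y$ interchanged.*

*Proof.* For $x\in X(k)$, the commutator relation gives
$$f^{C_Y,\chi}(xg)=\int_{[Y]}f^{D,\chi}(yg)\,\psi(-\langle x,y\rangle)\,dy.$$
So the first formula is the Fourier expansion along $Y$. Integrating it over $[X]$ gives the second. ∎

Fix a height $\|\cdot\|$ on $GL_t(\mathbb A)$ and put $\langle h\rangle=\inf_{\gamma\in GL_t(k)}\|\gamma h\|$.

**Lemma 2.2.** *For every $M\geq0$ and all sufficiently large $\sigma$,*
$$\sum_{\gamma\in N_t(k)\backslash GL_t(k)}\int_{M_{a\times t}(\mathbb A)}|W_\xi(J(\gamma h,x)g)|\,dx\ll\langle h\rangle^{-M}|\det h|^{-\sigma},$$
*with uniform convergence for $g$ in compact sets. The same holds with $x=0$ and no integration.*

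*Proof.* Write $h=ud\kappa$. Then $J(h,x)=\operatorname{diag}(ud,I)\,J(1,x\kappa^{-1})\operatorname{diag}(\kappa,I)$.

Let $b_i(x)$ be the diagonal Iwasawa coordinates of $J(1,x)$. At each place, $|b_i(x)|$ measures the distance from row $i$ to the span of the later rows. Hence $|b_i(x)|\le1$ for $i\le t$ and $|b_i(x)|\ge1$ for $i>t$. The product of all the $|b_i(x)|$ is $1$, and $\prod_{i>t}|b_i(x)|$ bounds the entries of $x$.

So (F2) makes $x$ bounded at each finite place and integral at almost all of them. At the infinite places it gives rapid decay in $x$ and $d$. The integral for $\gamma=1$, and also the value at $x=0$, is therefore at most $|\det d|^{-c}\Phi'(d_1,\dots,d_t)$ for a Schwartz–Bruhat function $\Phi'$.

For any exponents $\mu_i\ge2$ and some constant $C$, we have
$$\sum_{\delta\in(k^\times)^t}\Phi'(\delta d)\ll\prod_i|d_i|^{-\mu_i},\qquad \langle h\rangle\ll\Big(|\det d|^{-1}\prod_i(1+|d_i|)^2\Big)^{C}.$$
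Let $B$ be the Borel subgroup of $GL_t$. It follows that, for any $M'$ and all large $\sigma$, the sum over $N_t(k)\backslash B(k)$ is $\ll\langle h\rangle^{-M'}|\det h|^{-\sigma}\delta_B(d)^2$. The remaining sum of $\delta_B^2$ over $B(k)\backslash GL_t(k)$ is a fixed convergent Eisenstein series, which has moderate growth. ∎

For $0\le t\le n-1$ define
$$U_{\xi,t}(g)=\sum_\gamma W_\xi(\operatorname{diag}(\gamma,I_{n-t})g),\qquad V_{\xi,t}(g)=\sum_\gamma W_\xi(\operatorname{diag}(I_{n-t},\gamma)g),$$
where $\gamma$ runs over $N_t(k)\backslash GL_t(k)$. Put $U_\xi=U_{\xi,n-1}$ and $V_\xi=V_{\xi,n-1}$. We often omit $\xi$.

Let $w_0$ be the long Weyl element. The involution $g\mapsto w_0\,{}^tg^{-1}w_0$ interchanges the two constructions, replacing $(\Pi,\psi)$ by $(\tilde\Pi,\psi^{-1})$. So each statement about $U$ has a mirror statement about $V$.

By Lemma 2.2, $U$ and $V$ are smooth and of moderate growth. They are left invariant under $P(k)$ and $P'(k)$ respectively. The next lemma is also due to Cogdell and Piatetski-Shapiro.

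**Lemma 2.3.** *We have $U^{Y_t,\psi}=U_t$ and $V^{R_b,\psi}=V_{n-1-b}$. In particular $U^{N_n,\psi}=V^{N_n,\psi}=W$. The constant terms of $U$ and $V$ along each $N_{j,n-j}$ vanish.*

*Proof.* We have $U_t(g)=\sum_\delta U_{t-1}(\delta g)$, with one $\delta\in GL_t(k)$ for each nonzero last row $\delta_t$. The part $z\in\mathbb A^t$ of column $t+1$ above the diagonal acts on the $\delta$-term by $\psi(\delta_tz)$. Descending induction gives $U^{Y_t,\psi}=U_t$.

We show by induction on $t$ that $U_t$ has zero constant term along $N_{j,t+1-j}\subset GL_{t+1}$ for $1\le j\le t$. Integration over the first $j$ entries of $z$ leaves only the terms in which $\delta_t$ begins with $j$ zeros. If $j=t$ there are none. Otherwise we may take these $\delta$ in $\operatorname{diag}(I_j,GL_{t-j}(k))$. They then normalize $N_{j,t-j}$, and the induction hypothesis applies to each term.

The statements for $V$ are the mirror images. ∎

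## 3. What the functional equations give

Let $0\le t\le n-2$ and $a=n-1-t$. Split the indices $1,\dots,n$ into two lists
$$(\alpha_1,\dots,\alpha_{a+1})=(1,\dots,a,n),\qquad(\beta_1,\dots,\beta_t)=(a+1,\dots,n-1).$$
Put
$$\theta(u)=\psi\Big(\sum_{i=1}^a u_{\alpha_i,\alpha_{i+1}}\Big),\qquad \iota(h)=\operatorname{diag}(I_a,h,1)\quad(h\in GL_t).$$
Then $\theta$ is a character of $[R_a]$ fixed by $\iota(GL_t)$. The following is a form of the basic identity of [CPS2].

**Proposition 3.1.** *Let $1\le t\le n-2$, and suppose that $L(s,\Pi\times\tau)$ is nice for all $\tau\in\mathcal T^S(t)$. If $\xi$ is fixed by $\iota(GL_t(\mathcal O_v))$ for all $v\in S$, then*
$$(U_\xi-V_\xi)^{R_a,\theta}(\iota(h))=0\qquad\text{for all } h\in GL_t(\mathbb A).$$

*Proof.* We may assume that $\xi$ is a pure tensor. Put $A(h)=U^{R_a,\theta}(\iota(h))$ and $B(h)=V^{R_a,\theta}(\iota(h))$. These are functions on $[GL_t]$, right invariant under $GL_t(\mathcal O_v)$ for $v\in S$.

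*Computing $A$.* For $1\le p\le a+1$, let $C_p$ be the unipotent group whose off-diagonal entries lie in the positions
$$(\alpha_i,\alpha_{i'})\ \ (i<i'),\qquad(\alpha_i,\beta_j)\ \ (i<p),\qquad(\beta_j,\alpha_i)\ \ (i>p).$$
These groups lie in $P$, and $C_{a+1}=R_a$. The groups $C_{p+1}$ and $C_p$, with the character $\theta$, form an exchange. Here $X$ consists of the entries $(\alpha_p,\beta_j)$ and $Y$ of the entries $(\beta_j,\alpha_{p+1})$.

Let $w_1\in P(k)$ be the permutation matrix with $e_{\beta_j}\mapsto e_j$ and $e_{\alpha_i}\mapsto e_{t+i}$. It conjugates $(C_1,\theta)$ to $(Y_t,\psi)$. Put $W_1(g)=W_\xi(gw_1)$. Lemmas 2.1–2.3 give
$$A(h)=\int U_t\big(J(1,x)J(h,0)w_1\big)\,dx=|\det h|^{-a}\sum_\gamma\int W_1(J(\gamma h,x))\,dx .$$

*Computing $B$.* Let $w_2\in P'(k)$ be the permutation matrix with $e_{\alpha_i}\mapsto e_i$ and $e_{\beta_j}\mapsto e_{a+1+j}$. It conjugates $(R_a,\theta)$ to $(R_a,\psi)$. By Lemma 2.3,
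$$B(h)=\sum_\gamma W_\xi(\operatorname{diag}(I_{a+1},\gamma h)w_2)=\sum_\gamma W_1\begin{pmatrix}0&I_{a+1}\\\gamma h&0\end{pmatrix}.\tag{3.1}$$
By Lemma 2.2 and its mirror, for every $M$ and all large $\sigma$,
$$A(h)\ll\langle h\rangle^{-M}|\det h|^{-\sigma},\qquad B(h)\ll\langle h\rangle^{-M}|\det h|^{\sigma}.$$

*Comparing them.* Let $\varphi$ be a cusp form or an absolutely convergent Eisenstein series on $GL_t$. Suppose that it comes from a pure tensor in $\tau=\operatorname{Ind}(\tau_1\otimes\dots\otimes\tau_l)$ with all $\tau_i\in\mathcal T^S(t)$.

Assume first that every $\tau_v$ is irreducible. This holds outside a countable union of hypersurfaces in the Eisenstein parameter. Then $L(s,\Pi\times\tau)=\prod_i L(s,\Pi\times\tau_i)$ is nice. Unfolding gives
$$\int_{[GL_t]}A(h)\varphi(h)|\det h|^{s+\frac{a-1}2}dh=\prod_v\Psi_v(s)\qquad(\operatorname{Re}s\gg0),$$
$$\int_{[GL_t]}B(h)\varphi(h)|\det h|^{s+\frac{a-1}2}dh=\prod_v\Psi^\vee_v(s)\qquad(\operatorname{Re}s\ll0).$$
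The local integrals are formed from $W_1$ and the Whittaker coefficient of $\varphi$.

By (F3) and niceness, both products continue to the same entire function. It has at most exponential growth in vertical strips, and it is bounded on vertical lines far to the right and far to the left. By the Phragmén–Lindelöf principle it is bounded in vertical strips. Mellin inversion and a shift of contour now give
$$\int_{[GL_t]}(A-B)(h)\,\phi(|\det h|)\,\varphi(h)\,dh=0\qquad\text{for all }\phi\in C_c^\infty(|\mathbb A^\times|).$$

By continuity in the Eisenstein parameter, this holds without the irreducibility assumption. It also holds if some $\tau_i$ is ramified at a place $v\in S$, since averaging over $GL_t(\mathcal O_v)$ then kills $\varphi$. By (F4), $A=B$. ∎

**Proposition 3.2.** *Let $1\le m\le n-2$, and suppose that $L(s,\Pi\times\tau)$ is nice for all $\tau\in\mathcal T(m)$. Then $(U_\xi-V_\xi)^{R_{n-2-m},\psi}=0$ for all $\xi$.*

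*Proof.* Put $F=U-V$ and $F_b=F^{R_b,\psi}$. Lemma 2.3 gives $F_{n-1}=0$. Suppose that $F_a=0$, where $n-1-m\le a\le n-1$. We show that $F_{a-1}=0$.

Expand $F_{a-1}$ along row $a$ of $N_n$. The characters are indexed by column vectors in $k^{n-a}$. The function $F_{a-1}$ is left invariant under those $\operatorname{diag}(I_a,\delta)$ that lie in $P(k)$. Under this group, every vector is equivalent to zero, to the first basis vector, or to the last basis vector.

- The zero vector contributes nothing, because $F$ has zero constant term along $N_{a,n-a}$.
- The first basis vector gives $F_a=0$.
- If $a<n-1$, the last basis vector gives $F^{R_a,\theta}$. This vanishes by Proposition 3.1 with $t=n-1-a\le m$, applied to all translates of $\xi$.

So every Fourier coefficient of $F_{a-1}$ vanishes. ∎

For $m=n-3$, a closely related statement is the main theorem of [JL2].

## 4. Proof of Theorem A when $S$ is empty

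For $m,c\ge1$ put
$$Q_{m,c}=\left\{\begin{pmatrix}h&z\\0&I_c\end{pmatrix}:h\in GL_m,\ z\in M_{m\times c}\right\}\subset GL_{m+c}.$$

**Lemma 4.1.** *Let $F$ be a nonzero continuous function on $Q_{m,c}(k)\backslash GL_{m+c}(\mathbb A)$ whose constant terms along $N_{j,m+c-j}$ vanish for $1\le j\le m$. If $b\ge0$ and $bc<m$, then $F^{R_b,\psi}\ne0$.*

*Proof.* We use induction on $b$, for all $m$ and $c$ at once. The case $b=0$ is trivial, so let $b\ge1$.

Expand $F$ along $Z=N_{m,c}$. Its characters are $\psi_A(z)=\psi(\operatorname{tr}Az)$ with $A\in M_{c\times m}(k)$. Some coefficient $F_A=F^{Z,\psi_A}$ is nonzero, and $A\ne0$ by hypothesis. For $\delta\in GL_m(k)$ we have
$$F_A(\operatorname{diag}(\delta,I_c)g)=F_{A\delta}(g).$$
So we may assume that $\ker A$ is spanned by $e_1,\dots,e_{m'}$. Put $c'=m-m'=\operatorname{rank}A$. Then
$$1\le c'\le c,\qquad m'\ge m-c>(b-1)c\ge(b-1)c'.$$
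In particular $m'\ge b$.

Choose $g_0$ with $F_A(g_0)\ne0$, and put $F'(h)=F_A(\operatorname{diag}(h,I_c)g_0)$ for $h\in GL_m(\mathbb A)$. Since $A\delta=A$ for $\delta\in Q_{m',c'}(k)$, the function $F'$ is left invariant under this group.

The character $\psi_A$ is trivial on the first $m'$ rows of $Z$. So for $j\le m'$, the constant term of $F'$ along $N_{j,m-j}$ contains the constant term of $F$ along $N_{j,m+c-j}$ as an inner integral. It therefore vanishes. By induction, $F'$ has a nonzero $\psi$-coefficient along the first $b-1$ rows of $N_m$.

In this nonzero integral, omit the integration over the rows of $Z$ below row $b$. Since $b\le m'$, we find that $F$ has a nonzero coefficient, for the character $\psi(u_{1,2}+\dots+u_{b-1,b})$, along the group
$$\{u\in R_b:\ u_{b,j}=0\text{ for }b<j\le m\}.$$
Expand this coefficient along the missing entries $u_{b,j}$. For some $y=(y_{b+1},\dots,y_m)\in k^{m-b}$, the function $F$ then has a nonzero coefficient along $R_b$ for the character
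$$\psi\Big(u_{1,2}+\dots+u_{b-1,b}+\sum_{b<j\le m}u_{b,j}y_j\Big).$$
The constant term of $F$ along $N_{b,m+c-b}$ vanishes, so $y\ne0$. Conjugation by a suitable $\operatorname{diag}(I_b,\delta,I_c)\in Q_{m,c}(k)$ turns $y$ into $(1,0,\dots,0)$. Hence $F^{R_b,\psi}\neq0$. ∎

*Proof of Theorem A(1).* Put $r=\lfloor n/2\rfloor$ and $b=n-2-r$. Then
$$0\le b\le n-3,\qquad 2b<n-2 .$$
Let $w$ be the permutation matrix of the transposition $(n-1,n)$, and put
$$E(g)=U_\xi(wg)-U_\xi(g).$$
The element $w$ normalizes $Q_{n-2,2}\subset P$ and the groups $N_{j,n-j}$ with $j\le n-2$. So $E$ is left $Q_{n-2,2}(k)$-invariant, and its constant terms along these groups vanish.

The element $w$ also normalizes $R_b$, fixes its character $\psi$, and lies in $P'(k)$. By Proposition 3.2,
$$E^{R_b,\psi}(g)=V^{R_b,\psi}(wg)-V^{R_b,\psi}(g)=0 .$$
Lemma 4.1, with $m=n-2$ and $c=2$, now gives $E=0$.

Since $P(k)$ and $w$ generate $G(k)$, the function $U_\xi$ is left $G(k)$-invariant. It has moderate growth and is cuspidal. The map $\xi\mapsto U_\xi$ is injective, because $U_\xi$ has Whittaker coefficient $W_\xi$. So the $K$-finite vectors of $\Xi$ embed in the space of cusp forms with central character $\omega_\Pi$. That space is semisimple, so the quotient $\Pi$ of $\Xi$ occurs in it. ∎

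## 5. Proof of Theorem A when $S$ is not empty

Proposition 3.1 now applies only to special vectors, so we cannot conjugate freely by rational elements. We use instead a chain of Fourier expansions in each of which the relevant orbit is open. A suitable vector at $S$ then removes all terms except those reached by rational elements close to $1$ at $S$.

### Localizing Fourier expansions

Write $\Xi=\Xi_S\otimes\Xi^S$ and $k_S=\prod_{v\in S}k_v$. The words *small* and *close* refer to the topology of $k_S$.

We regard $U$ and $V$ as the linear forms $\xi\mapsto U_\xi(1)$ and $\xi\mapsto V_\xi(1)$. Consider any linear form $\lambda$ on $\Xi$ for which the functions $g\mapsto\lambda(g\xi)$ are smooth. If $\lambda$ is $C(k)$-invariant, put $\lambda^{C,\chi}(\xi)=\int_{[C]}\lambda(c\xi)\overline{\chi(c)}\,dc$. For $\eta\in\Xi_S$, let $\lambda[\eta]$ be the form $\xi'\mapsto\lambda(\eta\otimes\xi')$ on $\Xi^S$.

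Suppose that $C\subset C'$, that $\chi'$ extends $\chi$, and that $\lambda$ is $C'(k)$-invariant. Then
$$\lambda^{C,\chi}[\eta]=0\quad\Longrightarrow\quad\lambda^{C',\chi'}[\eta]=0.\tag{5.1}$$
Indeed, $C$ is subnormal in $C'$, so we may assume that it is normal. The function $c\mapsto\lambda^{C,\chi}(c(\eta\otimes\xi'))$ on $C'(\mathbb A)$ is then left $C'(k)$-invariant and vanishes on $C'(\mathbb A^S)$. It vanishes identically by weak approximation.

**Lemma 5.1.** *Let $C'=C\rtimes Z$, with $Z$ a vector group. Let $\chi'$ be a character of $[C']$ with restriction $\chi$ to $C$. Let $H\subset G$ be a $k$-subgroup that normalizes $C$ and $C'$ and fixes $\chi$. Assume:*

$(*)$ *for every neighbourhood $\Omega$ of $1$ in $H(k_S)$, each extension of $\chi$ to $[C']$ that is sufficiently close to $\chi'$ is conjugate to $\chi'$ under $H(k)\cap\Omega$.*

*Then for each $\eta\in\Xi_S$ there is $\eta'\in\Xi_S$ such that, for every $\lambda$ invariant under $C'(k)$ and $H(k)$,*
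$$\lambda^{C,\chi}[\eta']=0\iff\lambda^{C',\chi'}[\eta]=0 .$$

*Proof.* Let $\eta'$ be the average of $\overline{\chi'(z)}\,z\eta$ over a large compact open subgroup $Z_0\subset Z(k_S)$. Then $\lambda^{C',\chi'}[\eta']=\lambda^{C',\chi'}[\eta]$, so (5.1) gives the forward implication.

Fourier expansion along $Z$ gives
$$\lambda^{C,\chi}[\eta']=\sum_{\chi''}\lambda^{C',\chi''}[\eta],$$
where $\chi''$ runs over the extensions of $\chi$ that agree with $\chi'$ on $Z_0$. By $(*)$ we can choose $Z_0$, independently of $\lambda$, so that each such $\chi''$ has the form $c\mapsto\chi'(\delta c\delta^{-1})$ with $\delta\in H(k)$ and $\delta_S\eta=\eta$. The corresponding term is $\lambda^{C',\chi'}[\eta]\circ\delta^S$. This gives the reverse implication. ∎

Call a pair $(C,\chi)$ with $C\subset P\cap P'$ *good* if, for some $\eta\in\Xi_S$,
$$U^{C,\chi}[\eta]=V^{C,\chi}[\eta]\ne0 .$$
Suppose that the groups $C'$ and $H$ in Lemma 5.1 lie in $P\cap P'$. Applying the lemma to $U$ and to $U-V$ shows that goodness passes from $(C',\chi')$ to $(C,\chi)$.

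**Lemma 5.2.** *For an exchange inside $P\cap P'$, the pair $(C_X,\chi)$ is good if and only if $(C_Y,\chi)$ is good.*

*Proof.* Suppose that $(C_Y,\chi)$ is good. Lemma 5.1, with $Z=Y$ and $H=X$, shows that $(D,\chi)$ is good, say for $\eta$. By Lemma 2.1, $U^{C_X,\chi}[y_S\eta]\ne0$ for some $y\in Y(k)$.

The form $(U-V)^{D,\chi}$ is $Y(k)$-invariant, so $(U-V)^{D,\chi}[y_S\eta]=0$. By (5.1), $(C_X,\chi)$ is good. The converse is symmetric. ∎

From now on we use the notation of §3 with $t=r=\lfloor n/2\rfloor$ and $a=n-1-r$. On all groups below, put
$$\chi(u)=\psi\Big(\sum_{i=1}^au_{\alpha_i,\alpha_{i+1}}+\sum_{j=1}^{r-1}u_{\beta_j,\beta_{j+1}}\Big).$$

### Step 1. The pair $(R_a\,\iota(N_r),\chi)$ is good

Choose a finite place $v_1\notin S$. By (F1), we may prescribe the functions $h\mapsto W_{\xi_v}(\operatorname{diag}(I_{a+1},h)w_2)$ as follows.

- For $v\in S$, take the function supported on $N_r(k_v)GL_r(\mathcal O_v)$ and equal to $1$ on $GL_r(\mathcal O_v)$. After averaging, $\xi_v$ is fixed by $\iota(GL_r(\mathcal O_v))$.
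- At $v_1$, take $W_\rho(h)\mathbf 1_{|\det h|=1}$. Here $W_\rho$ is a Whittaker function of a supercuspidal representation $\rho$ of $GL_r(k_{v_1})$, with $W_\rho(1)=1$.

The function $B$ of (3.1) is nonzero for some choice of the other components of $\xi$. Otherwise (5.1), applied to $S\cup\{v_1\}$ and $R_a\subset w_2^{-1}N_nw_2$, would give $W_\xi(w_2)=0$ for all such choices, which is false.

The function $B$ is also cuspidal on $GL_r$. Indeed, each value of a constant term of $B$, viewed as a linear form in $W_\rho$, factors through a proper Jacquet module of $\rho$.

By the Fourier–Whittaker expansion of cuspidal functions, the $(N_r,\psi)$-coefficient of $B$ is nonzero at some $h\in GL_r(\mathbb A)$. Put $\eta=\iota(h_S)\xi_S$. Then $V^{R_a\iota(N_r),\chi}[\eta]\neq0$. Proposition 3.1 gives $(U-V)^{R_a,\theta}[\eta]=0$, and (5.1) completes the step.

### Step 2. Passing to $2\times2$ blocks

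Call a sequence of integers $\mathbf p=(p_1,\dots,p_r)$ *admissible* if
$$p_1\ge1,\qquad p_r=a+1,\qquad p_{j+1}-p_j\in\{0,1\}.$$
It defines a partial order on the indices by
$$\alpha_i\prec\alpha_{i'}\ (i<i'),\quad\beta_j\prec\beta_{j'}\ (j<j'),\quad\alpha_i\prec\beta_j\ (i<p_j),\quad\beta_j\prec\alpha_i\ (i>p_j).$$
Let $C(\mathbf p)$ be the unipotent group with off-diagonal entries in these positions. It lies in $P\cap P'$, because $\alpha_1$ is minimal and $\alpha_{a+1}$ is maximal. No index lies strictly between $\alpha_i$ and $\alpha_{i+1}$, or between $\beta_j$ and $\beta_{j+1}$. So $\chi$ is a character of $[C(\mathbf p)]$.

Suppose that two admissible sequences differ only in the $j$-th entry, which is $i+1$ in one and $i$ in the other. Their groups then form an exchange, with $X$ and $Y$ the root groups at $(\alpha_i,\beta_j)$ and $(\beta_j,\alpha_{i+1})$.

The group in Step 1 is $C(a+1,\dots,a+1)$. Lower $p_1,\dots,p_{r-1}$ by one, in this order. Then lower $p_1,\dots,p_{r-2}$ by one, and continue in this way. We end at
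$$p_j=a+1-r+j,\qquad\text{so that}\quad p_1=n+1-2r\in\{1,2\}.$$
All the sequences passed through are admissible. By Lemma 5.2, the final pair is good.

Reorder the basis as $\beta_1,\alpha_{p_1},\dots,\beta_r,\alpha_{p_r}$, preceded by $\alpha_1$ if $n$ is odd. The last two basis vectors do not move, so $P$ and $Q_{n-2,2}$ keep their shape. The group $P'$ is the stabilizer of the line through $e_{\alpha_1}$. In the new basis $\chi(u)=\psi(\sum_i u_{i,i+2})$.

Let $L_l$ be the unipotent radical of type $(n-2l,2,\dots,2)$, with $l$ final blocks of size two. Then
$$L_0=1,\qquad L_l=L_{l-1}\rtimes Z_l,\qquad Z_l\simeq M_{(n-2l)\times2}.$$
We have shown that $(L_r,\chi)$ is good.

It follows that $(L_{r-1},\chi)$ is good. For even $n$ the two groups coincide. For odd $n$, apply Lemma 5.1 with
$$H=\left\{\operatorname{diag}(1,d,\dots,d):d=\begin{pmatrix}1&x\\0&y\end{pmatrix}\right\}\subset P\cap P' .$$
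This group fixes $\chi$ on $L_{r-1}$. It carries the character $\psi(u_{1,3})$ of $Z_r$ to $\psi(xu_{1,2}+yu_{1,3})$, so $(*)$ holds.

### Step 3. A new invariance

Let $\eta$ be a vector for which $(L_{r-1},\chi)$ is good. For $c\in k$, let $y(c)$ be block diagonal with $r$ blocks $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$, preceded by a block $1$ if $n$ is odd. Then $y(c)$ lies in $P'(k)$, normalizes $L_{r-1}$ and $Q_{n-2,2}$, and fixes $\chi$ on $L_{r-1}$. Put
$$\lambda_c(\xi)=U(y(c)\xi)-U(\xi).$$
This form is $Q_{n-2,2}(k)$-invariant. If $c$ is small enough that $y(c)_S$ fixes $\eta$, then
$$\lambda_c^{L_{r-1},\chi}(\eta\otimes\xi')=V^{L_{r-1},\chi}\big(y(c)(\eta\otimes\xi')\big)-V^{L_{r-1},\chi}(\eta\otimes\xi')=0 .$$

Now apply Lemma 5.1 to $L_l=L_{l-1}\rtimes Z_l$ for $l=r-1,\dots,1$ in turn, with $H=GL_{n-2l}$ in the upper left corner. These groups all lie in $Q_{n-2,2}$.

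The characters of $[Z_l]$ correspond to $2\times(n-2l)$ matrices, and $\chi$ corresponds to $A_0=(0\ \ I_2)$. A matrix $A$ close to $A_0$ equals $A_0\delta$, where $\delta$ is the identity matrix with its last two rows replaced by $A$. So $(*)$ holds.

The vector given by Lemma 5.1 does not depend on the linear form. We therefore obtain a single $\eta_0\in\Xi_S$ such that
$$U[\eta_0]\ne0,\qquad\lambda_c[\eta_0]=0\quad\text{for all small }c\in k.\tag{5.2}$$

### Step 4. Conclusion

Let $\Gamma$ be the group of $\gamma\in G(k)$ such that $\gamma_S$ fixes $\eta_0$ and $\gamma^S$ fixes $U[\eta_0]$. It contains all elements of $P(k)$ close to $1$.

Write $E_{i,j}$ for the matrix units. Since $y(c)\in P(k)(1+cE_{n,n-1})$, (5.2) shows that $\Gamma$ contains $1+cE_{n,n-1}$ for small $c$. Take commutators with $1+c_0E_{n-1,j}$, where $j\le n-2$ and $c_0\ne0$ is small. This shows that $\Gamma$ contains $1+cE_{n,j}$ for all $j<n$ and all small $c$.

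Every element of $G(k)$ close to $1$ is a product of such matrices and an element of $P(k)$ close to $1$. Hence $\Gamma\supset G(k)\cap K'$ for a compact open subgroup $K'\subset G(k_S)$ that fixes $\eta_0$.

We finish as in [CPS1]. By weak approximation, $G(\mathbb A)=G(k)K'G(\mathbb A^S)$. So for $\xi'\in\Xi^S$, the formula
$$\varphi_{\xi'}(\gamma\kappa g)=U(\eta_0\otimes g\xi')\qquad(\gamma\in G(k),\ \kappa\in K',\ g\in G(\mathbb A^S))$$
defines a function on $[G]$. It has central character $\omega_\Pi$ and inherits moderate growth from $U$. For $K$-finite $\xi'$ it is an automorphic form, and it generates an admissible module [BJ, §§4–5].

The map $\xi'\mapsto\varphi_{\xi'}$ is injective. Indeed, $U[\eta_0]\neq0$ implies that $W_{\eta_0}(\gamma_S)\ne0$ for some $\gamma\in P(k)$. If $\varphi_{\xi'}=0$, then $U(\gamma_S\eta_0\otimes g\xi')=0$ for all $g\in G(\mathbb A^S)$. The argument for (5.1) then gives $W_{\eta_0}(\gamma_S)W_{\xi'}=0$, so $\xi'=0$.

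Choose a $K$-finite $\xi'=\otimes\xi'_v$ such that each $\xi'_v$ has nonzero image in $\Pi_v$. Then $\xi'_v$ generates $\Xi_v$. Let $\Pi'$ be an irreducible quotient of the module generated by $\varphi_{\xi'}$. It is automorphic. For each $v\notin S$ there is a nonzero map $\Xi_v\to\Pi'_v$, so $\Pi'_v\simeq\Pi_v$. This proves Theorem A. ∎

## 6. The bound is optimal

The following example is in the spirit of Piatetski-Shapiro's example for $GL_4$ [PS].

**Proposition 6.1.** *For every $k$ and every $n\ge4$, there is a non-automorphic $\Pi$ such that $L(s,\Pi\times\tau)$ is nice for all $\tau\in\mathcal T(\lfloor n/2\rfloor-1)$.*

*Proof.* Put $r=\lfloor n/2\rfloor$. Let $v$ be a finite place and $\rho$ a supercuspidal representation of $GL_r(k_v)$. There is a cuspidal $\pi$ on $GL_n(\mathbb A)$ such that $\pi_v$ has cuspidal support $\{\rho|\cdot|^{s_1},\rho|\cdot|^{s_2}\}$, together with a character if $n$ is odd.

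To see this, take $f=\otimes f_u\in C_c^\infty(G(\mathbb A))$ with $f(1)\ne0$. Choose $f_v$ in the required Bernstein component, a second factor in a supercuspidal component, and a third factor with very small support. Then $\sum_{\gamma\in G(k)}f(\gamma g)$ is nonzero and cuspidal. Take any cuspidal $\pi$ not orthogonal to it.

Define $\Pi$ by replacing $\pi_v$ with the irreducible representation in which $(s_1,s_2)$ becomes $(s_1+z,s_2-z)$, for a generic $z$. The central character is unchanged.

If $\tau$ has rank less than $r$, the tensor product of the parameters of $\rho$ and $\tau_v$ has no inertia invariants. Its $L$-factor is therefore $1$, and its $\varepsilon$-factor is a monomial in $q_v^{-s}$. So $\Pi\times\tau$ and $\pi\times\tau$ have the same $L$- and $\varepsilon$-factors, and $L(s,\Pi\times\tau)$ is nice.

By [JS1], an automorphic representation that agrees with the cuspidal $\pi$ almost everywhere is isomorphic to $\pi$. So $\Pi$ is not automorphic. ∎

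## 7. Proof of Theorem B

Let $k$ have constant field $\mathbb F_q$ and genus $g$, and put $T=q^{-s}$. Fix a place $v_0$ and real numbers $\vartheta_1,\vartheta$ with
$$\kappa:=\frac{2(m+1)}n<\frac12<\vartheta_1<\vartheta<1-\kappa .$$
Implied constants depend only on $k,v_0,m,n,\vartheta_1,\vartheta$.

We choose the Satake parameters one degree at a time. In degree $\ell$ there are about $q^\ell/\ell$ places, while the functional equations impose only about $q^{\kappa\ell}$ conditions. The work lies in keeping the solutions bounded.

### The family of twists

Let $\mathcal F$ be a set of representatives for the unitary members of $\mathcal T(m)$ modulo twists by $|\det|^{it}$. It suffices to prove niceness for $\tau\in\mathcal F$. We use the following notation:

- $f(\tau)$ is the degree of the conductor of $\tau$;
- $a_\tau(v)$ is the sum of the inverse roots of the polynomial $L(s,\tau_v)^{-1}$ in $q_v^{-s}$;
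- $e(\tau)$ is the order of the finite group of $\zeta\in\mathbb C^\times$ with $\tau\otimes\zeta^{\deg\det}\simeq\tau$.

By Lafforgue [La, Théorème VI.10], every $\tau_v$ is tempered, so $|a_\tau(v)|\le m$. By the same theorem, the zeros of $L(s,\tau\times\tilde\tau')$ lie on $\operatorname{Re}s=1/2$.

**Lemma 7.1.** *For $x\geq0$,*
$$\#\{\tau\in\mathcal F:f(\tau)\le x\}\ll(1+x)^mq^{(m+1)x}.\tag{7.1}$$
*For $\tau,\tau'\in\mathcal F$, put $G_\ell(\tau,\tau')=\ell\sum_{\deg v=\ell,\ v\ne v_0}a_\tau(v)\overline{a_{\tau'}(v)}$. Then*
$$G_\ell(\tau,\tau')=e(\tau)\,q^\ell\,\mathbf 1_{\tau=\tau',\ e(\tau)\mid\ell}+O\big((1+f(\tau)+f(\tau'))\,q^{\ell/2}\big).\tag{7.2}$$

*Proof.* There are $O(q^j)$ effective divisors $\mathfrak n$ of degree $j$. Consider the $\tau$ of rank $d$ and conductor $\mathfrak n$. Twist them so that their central characters are trivial on a fixed idele $z$ of degree one. Their new vectors are linearly independent cuspidal functions on
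$$GL_d(k)\backslash GL_d(\mathbb A)/K_1(\mathfrak n)z^{\mathbb Z}.$$
This set maps to the set of vector bundles of rank $d$ and degree in $[0,d)$, with fibres of size at most $q^{dj}$.

Suppose that two consecutive Harder–Narasimhan slopes of a bundle $\mathcal E$, at the step $\mathcal E'$, differ by more than $j+2g-2$. Serre duality gives $H^1(\mathcal Hom(\mathcal E/\mathcal E',\mathcal E')(-\mathfrak n))=0$. So over $\mathcal E$ a function of level $\mathfrak n$ equals one of its constant terms, and a cuspidal function vanishes there. This is Harder's argument [Ha].

There remain $O((1+j)^{d-1})$ Harder–Narasimhan types. Each contains $O(1)$ bundles, since the semistable pieces lie in a finite set up to twist and the extension groups have bounded dimension. Summing over $\mathfrak n$ and $d$ gives (7.1).

For (7.2), note that $L(s,\tau\times\tilde\tau')$ is a rational function of $T$. It has poles only if $\tau=\tau'$. These are simple, at $T=\zeta$ and $T=\zeta/q$ with $\zeta^{e(\tau)}=1$. By [BH], the conductor of the pair has degree at most $m(f(\tau)+f(\tau'))$. So there are $O(1+f(\tau)+f(\tau'))$ zeros, all on $|T|=q^{-1/2}$.

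Now compare the coefficients of $T^\ell$ in $T\frac{d}{dT}\log L$. Places of degree less than $\ell$ contribute $O(q^{\ell/2})$. The ramified places and $v_0$ contribute $O(1+f(\tau)+f(\tau'))$. This gives (7.2). ∎

### The shape of $\Pi$

Choose a unitary idele class character $\mu$, ramified only at $v_0$, with $f(\mu)$ very large. It exists because every character of $\mathcal O_{v_0}^\times/\mathbb F_q^\times$ extends to such a character. No implied constant below depends on $\mu$. Put
$$\Pi_{v_0}=\mu_{v_0}\boxplus\mu_{v_0}^{-1}\boxplus1\boxplus\dots\boxplus1 .$$

For $v\ne v_0$ we shall choose a complex number $t_v$ with $|t_v|<1$. Let $\Pi_v$ be the unramified representation whose Satake parameters are the roots of
$$X^{n-1}(X-t_v)=(-1)^{n-1}(1-\bar t_vX).$$
These roots have sum $t_v$ and product $1$. They lie on the unit circle, because $X^{n-1}(X-t_v)/(1-\bar t_vX)$ is a Blaschke product. So $\Pi$ is tempered and has trivial central character.

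At $v\ne v_0$, the twisted $\varepsilon$-factors depend only on the product of the Satake parameters. Hence, whatever the $t_v$ are,
$$\varepsilon(s,\Pi\times\tau)=\varepsilon(s,\tau)^{n-2}\,\varepsilon(s,\tau\otimes\mu)\,\varepsilon(s,\tau\otimes\mu^{-1})=w_\tau\,(q^{1/2}T)^{D(\tau)} .$$
Here $|w_\tau|=1$ and, for $\tau$ of rank $d$,
$$D(\tau)=nd(2g-2)+(n-2)f(\tau)+f(\tau\otimes\mu)+f(\tau\otimes\mu^{-1}).$$

At $v_0$, the parameter of $\mu$ is a summand of that of $(\tau\otimes\mu)\times\tilde\tau$. So $f(\mu)\le m(f(\tau\otimes\mu)+f(\tau))$ by [BH]. By the choice of $\mu$, we may therefore assume that every $D(\tau)$ exceeds a constant $D_0$ as large as we please. In particular $1+f(\tau)\ll D(\tau)$.

Put
$$\mathcal F_\ell=\{\tau\in\mathcal F:\ D(\tau)\le2\ell,\ e(\tau)\mid\ell\}.$$
This set is empty for $\ell\le D_0/2$. If $\tau\in\mathcal F_\ell$, then one of $\tau$, $\tau\otimes\mu$, $\tau\otimes\mu^{-1}$ has conductor of degree at most $2\ell/n+2m$. So (7.1) gives
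$$\#\mathcal F_\ell\ll\ell^mq^{\kappa\ell}.\tag{7.3}$$

Write $\log L(s,\Pi\times\tau)=\sum_{\ell\ge1}p_\ell(\tau)T^\ell/\ell$. Then
$$p_\ell(\tau)=\ell\sum_{\deg v=\ell,\ v\ne v_0}t_v\,a_\tau(v)+p'_\ell(\tau),\qquad p'_\ell(\tau)\ll q^{\ell/2},\tag{7.4}$$
where $p'_\ell(\tau)$ involves only those $t_v$ with $\deg v<\ell$.

All local factors of $\Pi\times\tau$ are invariant under $T\mapsto\zeta T$ when $\zeta^{e(\tau)}=1$. Hence $e(\tau)$ divides $D(\tau)$, and $p_\ell(\tau)=0$ unless $e(\tau)\mid\ell$.

### The induction

For places $v\neq v_0$ of degree $\ell$, we construct $t_v$ in the form
$$t_v=\sum_{\tau'\in\mathcal F_\ell}z_{\ell,\tau'}\,\overline{a_{\tau'}(v)},\qquad\sum_{\tau'\in\mathcal F_\ell}|z_{\ell,\tau'}|\le\frac1{2m}.\tag{7.5}$$
This ensures that $|t_v|\le1/2$. For $\ell\le D_0/2$ it means $t_v=0$. Let $\ell>D_0/2$, and suppose that (7.5) holds in all smaller degrees.

*The target polynomials.* Let $\tau\in\mathcal F$ have $D=D(\tau)\le2\ell$. For $j<D/2$, the number $p_j(\tau)$ is already determined, and $\tau\notin\mathcal F_j$. So (7.2), (7.4) and (7.5) give
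$$p_j(\tau)\ll\min(q^j,\ Dq^{j/2})\qquad(j<D/2).$$
Define
$$F_\tau(T)=\exp\Big(\sum_{1\le j<D/2}p_j(\tau)\frac{T^j}j\Big)=\sum_{j\ge0}c_jT^j,$$
$$\Lambda_\tau(T)=\sum_{0\le j<D/2}\big(c_jT^j+w_\tau\,q^{D/2-j}\,\bar c_j\,T^{D-j}\big).$$
These do not depend on $\ell$. Adding a truncated Euler product to its reflection is a device also used by Gonek [Go]. By construction,
$$\Lambda_\tau(T)=w_\tau\,(q^{1/2}T)^D\,\overline{\Lambda_\tau}\big(1/(qT)\big),\tag{7.6}$$
where the bar conjugates the coefficients.

We show that $\Lambda_\tau$ has no zeros in $|T|\le q^{-\vartheta}$. Splitting the sum defining $\log F_\tau$ at $q^j=D^2$ gives
$$|\log F_\tau(T)|\ll D^{2-2\vartheta_1}=o(D)\qquad(|T|\le q^{-\vartheta_1}).$$
Cauchy's estimate then gives $|c_j|\le e^{o(D)}q^{\vartheta_1j}$. The coefficients of $\Lambda_\tau$ obey the same bound, because $D/2-j+\vartheta_1j\le\vartheta_1(D-j)$ for $j<D/2$.

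The series $\Lambda_\tau$ and $F_\tau$ agree in degrees below $D/2$. Hence, if $D_0$ is large,
$$\Big|\frac{\Lambda_\tau(T)}{F_\tau(T)}-1\Big|\le e^{o(D)}q^{-(\vartheta-\vartheta_1)D/2}\le\frac12\qquad(|T|\le q^{-\vartheta}).$$
So $\log\Lambda_\tau=\sum_j p_j^*(\tau)T^j/j$ is holomorphic and $O(D)$ on this disc. It follows that
$$p_j^*(\tau)=p_j(\tau)\quad(j<D/2),\qquad p_\ell^*(\tau)\ll\ell^2q^{\vartheta\ell}.\tag{7.7}$$

*Solving in degree $\ell$.* We require $p_\ell(\tau)=p^*_\ell(\tau)$ whenever $D(\tau)\le2\ell$. If $e(\tau)\nmid\ell$, both sides vanish, since $\Lambda_\tau$ is a polynomial in $T^{e(\tau)}$. The remaining conditions form the square linear system
$$\sum_{\tau'\in\mathcal F_\ell}G_\ell(\tau,\tau')\,z_{\ell,\tau'}=p_\ell^*(\tau)-p'_\ell(\tau)\qquad(\tau\in\mathcal F_\ell).$$

By (7.2) and (7.3), its matrix is $q^\ell\operatorname{diag}(e(\tau))$ plus a matrix whose absolute column sums are $O(\ell^{m+1}q^{(\kappa+1/2)\ell})$. Since $\kappa<1/2$, these sums are at most $q^\ell/2$ if $D_0$ is large. The system therefore has a solution. By (7.3), (7.4) and (7.7), it satisfies
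$$\sum_{\tau'}|z_{\ell,\tau'}|\ll\ell^{m+2}q^{-(1-\vartheta-\kappa)\ell}.\tag{7.8}$$

Only (7.5) was used from the earlier degrees, so the implied constant is independent of $\ell$ and $\mu$. Since $\vartheta+\kappa<1$, the sum in (7.8) is at most $1/(2m)$ if $D_0$ is large. This completes the induction.

### Conclusion

We now have $p_j(\tau)=p_j^*(\tau)$ for all $j$ and all $\tau\in\mathcal F$. So
$$L(s,\Pi\times\tau)=\Lambda_\tau(q^{-s}).$$
All local components are unitary, so $L(s,\tilde\Pi\times\tilde\tau)=\overline{\Lambda_\tau}(q^{-s})$. Both are polynomials in $q^{-s}$, and (7.6) is the required functional equation. This proves part 1.

By (7.8), $t_v\ll q_v^{-\delta}$ for some $\delta>0$. For any finite set of places $\Sigma$ containing $v_0$, it follows that
$$\log L^\Sigma(s,\Pi\times\tilde\Pi)=\sum_{v\notin\Sigma}|t_v|^2q_v^{-s}+O(1)$$
stays bounded as $s\to1^+$.

Suppose that an automorphic representation agrees with $\Pi$ outside $\Sigma$. By Langlands' supplement to [BJ], it is a constituent of a representation induced from cuspidal $\pi_1,\dots,\pi_l$. These are unitary, because the Satake parameters have absolute value one. Then
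$$L^\Sigma(s,\Pi\times\tilde\Pi)=\prod_{i,j}L^\Sigma(s,\pi_i\times\tilde\pi_j).$$
The diagonal factors have a pole at $s=1$, and no factor vanishes there. This contradiction proves part 2. ∎
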